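\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\wt}{wt}

\title{Time correlations in KPZ models with quenched initial conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
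The decay of temporal correlations in the KPZ universality class depends on the initial condition. It has been understood for the droplet and flat profiles, and for random profiles after averaging over the profile. We determine it for every deterministic initial condition that grows at most diffusively. For the inverse-gamma polymer and all $1\le r\le N/2$, the correlation between the free energies at times $r$ and $N$ equals, up to constants, $(r/N)^{1/3}$ times the probability that a Brownian motion stays above the initial profile between distances $r^{2/3}$ and $N^{2/3}$ from the origin. It follows that every number in $[1/3,\infty)$ is an autocorrelation exponent. For a fixed realization of the stationary initial condition the exponent is $\frac13+\frac43\gamma>1$, where $\gamma$ is the persistence exponent of Brownian motion above a quenched Brownian wall, and the logarithm of the correlation has Gaussian fluctuations. The formula and the quenched exponent also hold for the KPZ fixed point.
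\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $F_n$ be the height above the origin at time $n$ of an interface in the Kardar--Parisi--Zhang (KPZ) universality class. Experiments and heuristic arguments \cite{KK,TS,FS} indicate that
\[
\Corr(F_r,F_N)\approx (r/N)^{\lambda}\qquad\text{for } r\ll N .
\]
The \emph{autocorrelation exponent} $\lambda$ is $1/3$ for the droplet initial condition and $1$ for the flat one, although these two share the fluctuation exponents $1/3$ and $2/3$. This raises a basic question: given an initial profile $f$, what is the correlation, and which feature of $f$ determines it?

We answer this question for profiles of at most diffusive growth. In the inverse-gamma polymer, where the height is the free energy, we prove that
\begin{equation}\label{e:informal}
\Corr(F_r,F_N)\asymp \Big(\frac rN\Big)^{1/3}\,\P\Big(B(x)+f(x)\le 0\ \text{ for } r^{2/3}\le |x|\le N^{2/3}\Big).
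\end{equation}
Here $B$ is a two-sided Brownian motion with the variance of the stationary profile. No regularity of $f$ is assumed, and there is no restriction on how small $r/N$ may be.

\subsection{Contribution and earlier work}

Ferrari and Spohn \cite{FS} formulated predictions for the droplet, flat and stationary initial conditions. The droplet exponent was proved for exponential last passage percolation (LPP) in \cite{FO,BG}, for the KPZ equation in \cite{CGH}, and for the inverse-gamma polymer in \cite{BSS}. Basu, Ganguly and Zhang \cite{BGZ} proved the flat exponent in exponential LPP, sending first $N\to\infty$ and then $r/N\to0$. Shen \cite{Sh} obtained an upper bound for the flat inverse-gamma polymer that allows $r$ to stay fixed.

The starting point of this paper is the work of Basu and Shen \cite{BS}, who treat a large class of random diffusive profiles. They show that $1-\Corr(F_r,F_N)\asymp(1-r/N)^{2/3}$ for $r$ close to $N$, and this result includes deterministic profiles. For $r\le N/2$ they find $\lambda=1/3$ when the correlation is also averaged over the profile. That annealed correlation is produced by the randomness of the profile itself, and they expect a much smaller one for a fixed realization. The same expectation appears in \cite[Section 2.1]{BGZ}, together with the prediction that the flat exponent persists when $|f(x)|\le C|x|^{1/2-s}$ for some $s>0$. To our knowledge, no value had been proved or predicted for a typical diffusive profile.

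Formula \eqref{e:informal} settles these questions for the inverse-gamma polymer. It gives the sub-diffusive prediction with matching bounds up to constants. It shows that at the diffusive threshold the exponent varies continuously. It also identifies the quenched exponent, which is strictly larger than both the annealed exponent and the flat one.

The heuristic of \cite{FS,BGZ} is that the covariance comes from the event that the long polymer starts within $r^{2/3}$ of the origin. For a general $f$ the probability of this event cannot be computed, so we compare it with the covariance directly. There are three steps.
\begin{itemize}
\item The Brownian probability in \eqref{e:informal} changes by a bounded factor under sub-diffusive perturbations of an arbitrarily rough barrier (Section \ref{s:bm}). This absorbs the effect of the environment before time $r$. The tools are the FKG and Pr\'ekopa inequalities, which Mallein and Mi{\l}o\'s \cite{MM} also used for quenched walls.
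\item Gibbs resampling, in the spirit of Corwin and Hammond \cite{CH}, transfers these probabilities to the free energy profile with only a constant loss.
\item The upper bound on the covariance follows from a decomposition over nested boxes, related to those in \cite{BBF,BS}. The lower bound follows from a short inequality, Lemma \ref{l:hoeff}, which replaces the barrier constructions of \cite{BG,BGZ,BSS}. Its ingredients, Hoeffding's identity and positive association, were combined for spatial covariances in \cite{BBF}.
\end{itemize}

\subsection{The polymer with an initial condition}

Fix $\mu>0$. Let $\{Y_{\bf z}\}_{{\bf z}\in\Z^2}$ be i.i.d., with $1/Y_{\bf z}$ gamma distributed with shape $\mu$ \cite{Sep}. The weight of an up-right path is the product of the $Y_{\bf z}$ over its vertices other than the first. Let $Z_{{\bf a},{\bf b}}$ be the total weight of the paths from ${\bf a}$ to ${\bf b}$. An initial condition is a function $f:\Z\to[-\infty,\infty)$ with $f(0)=0$; it is $\log W$ in the notation of \cite{BS}. The free energy at time $n$ is
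\[
F_n=\log\sum_{x\in\Z}e^{f(x)}Z_{(x,-x),(n,n)} .
\]
Covariances and correlations are always taken over the weights $Y_{\bf z}$, with $f$ held fixed.

Let $\Psi_k=(\log\Gamma)^{(k+1)}$ and $\sigma^2=2\Psi_1(\mu/2)$. Let $B$ be a two-sided Brownian motion with $B(0)=0$ and $\Var B(1)=\sigma^2$. Define
\[
\pi=\pi_f(r,N)=\P\Big(B(x)+f(x)\le0\ \text{ for all } x\in\Z \text{ with } r^{2/3}\le|x|\le N^{2/3}\Big).
\]

\subsection{Assumption on the initial condition}

Given $r\le N$ and $K\ge2$, we impose only an upper bound on $f$.

\medskip\noindent
\textbf{Assumption D$(K)$:} $\quad f(x)\le K\max\big\{r^{1/3},\ |x|^{1/2},\ |x|N^{-1/3}\big\}$ for all $x\in\Z$.
\medskip

If $f(x)\le K|x|^{1/2}$, the assumption holds for all $r$ and $N$. A random walk satisfies it with $K$ of order $\sqrt{\log\log(N/r)}$, and for this reason we keep track of the dependence on $K$.

\subsection{Main results on the quenched time correlation}

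\begin{theorem}\label{t:main}
There is a constant $C=C(\mu)$ such that, for all $K\ge2$, all integers $1\le r\le N/2$ and every $f$ satisfying \textbf{\textup{Assumption D$(K)$}},
\[
e^{-K^C}\,r^{2/3}\,\pi_f(r,N)\le\Cov(F_r,F_N)\le e^{K^C}\,r^{2/3}\,\pi_f(r,N).
\]
The same bounds hold for $\Corr(F_r,F_N)$, with $(r/N)^{1/3}$ in place of $r^{2/3}$.
\end{theorem}

For $a\in\R$, let $\nu(a)$ be the lowest Dirichlet eigenvalue of the Ornstein--Uhlenbeck operator $-\frac12(\partial_u^2-u\partial_u)$ on $(a,\infty)$, and put $\nu(-\infty)=0$. The function $\nu$ increases continuously from $0$ to $\infty$. The eigenfunctions $u$ and $u^2-1$ give $\nu(0)=1/2$ and $\nu(1)=1$.

\begin{theorem}\label{t:sqrt}
Let $a_+,a_-\in[-\infty,\infty)$ and $f(x)=\sigma a_\pm\sqrt{|x|}+\varrho(x)$ for $\pm x>0$, where
\begin{equation}\label{e:sum}
\sum_{k\ge0}2^{-k/2}\max_{0<|x|\le2^k}|\varrho(x)|<\infty .
\end{equation}
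There is a constant $C=C(\mu,f)$ such that for all $1\le r\le N/2$,
\[
C^{-1}\Big(\frac rN\Big)^{\lambda}\le\Corr(F_r,F_N)\le C\Big(\frac rN\Big)^{\lambda},\qquad \lambda=\frac13+\frac23\big(\nu(a_+)+\nu(a_-)\big).
\]
If \eqref{e:sum} is weakened to $\varrho(x)=o(\sqrt{|x|})$, the correlation is $(r/N)^{\lambda+o(1)}$ as $N/r\to\infty$.
\end{theorem}

Thus $\lambda=1/3$ for the droplet, $\lambda=2/3$ for the half-flat profile, $\lambda=1$ for every sub-diffusive profile, and $\lambda=5/3$ for $f(x)=\sigma\sqrt{|x|}$. All values in $[1/3,\infty)$ occur.

To state the result for random profiles, let $V$ be an independent copy of $B$. By \cite[Theorem 1.1]{MM} there is a deterministic function $\gamma$ such that, almost surely,
\begin{equation}\label{e:MM}
\P\big(B(s)+\beta V(s)\le\sigma\ \text{ for }0\le s\le t\ \big|\ V\big)=t^{-\gamma(\beta)+o(1)}\qquad(t\to\infty).
\end{equation}
It does not depend on $\sigma$. It is convex and strictly increasing on $[0,\infty)$, with $\gamma(0)=1/2$.

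\begin{theorem}\label{t:quenched}
Let $f$ be a two-sided random walk whose i.i.d.\ increments have mean zero, variance $\beta^2\sigma^2$ with $\beta>0$, and a finite moment of some order greater than $2$. Put
\[
\lambda(\beta)=\frac13+\frac43\gamma(\beta)>1 .
\]
\begin{enumerate}[(i)]
\item For almost every $f$ and every $\varepsilon>0$, we have $\Corr(F_r,F_N)=(r/N)^{\lambda(\beta)+o(1)}$ as $N\to\infty$, uniformly in $1\le r\le N^{1-\varepsilon}$.
\item As $N/r\to\infty$, the law over $f$ of
\[
\frac{\log\Corr(F_r,F_N)+\lambda(\beta)\log(N/r)}{\sqrt{\log(N/r)}}
\]
converges to a centered Gaussian law, whose variance is positive and depends only on $\beta$.
\end{enumerate}
\end{theorem}

\begin{remark}
The stationary initial condition has $\beta=1$ for every $\mu$. Its quenched exponent is therefore the universal number $\frac13+\frac43\gamma(1)$, for which we know no closed form. Averaging $\pi_f$ over a Brownian $f$ would give the flat value $(r/N)^{2/3}$, but this average is carried by rare profiles. Part (ii) shows that the $o(1)$ in part (i) cannot be replaced by a bounded factor.
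\end{remark}

\begin{remark}
For $f(x)\le K|x|^{1/2}$, Theorem \ref{t:main} and \cite[Theorem 1.1]{BS} together describe both distant and nearby times. The analogue of Theorem \ref{t:main} for the KPZ fixed point is Theorem \ref{t:fp}.
\end{remark}

\subsection{Organization of the paper}

Section \ref{s:prelim} states the estimates that we need for the polymer and for Brownian motion. Theorem \ref{t:main} is proved in Section \ref{s:main}, and Theorems \ref{t:sqrt} and \ref{t:quenched} in Section \ref{s:exp}. The estimates of Section \ref{s:prelim} that are not quoted from the literature are proved in Section \ref{s:proofs}. Section \ref{s:fp} treats the KPZ fixed point.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

The vertex $(n+x,n-x)$ has \emph{time} $n$ and \emph{position} $x$. From now on we multiply every weight by $e^{\Psi_0(\mu/2)}$. This removes the leading term $-2n\Psi_0(\mu/2)$ from $F_n$ and changes no covariance. With these weights, $h(x,m;y,n)$ is the logarithm of the partition function from position $x$ at time $m$ to position $y$ at time $n$. We write
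\[
\ell=r^{2/3},\qquad L=N^{2/3},
\]
and we omit integer parts. The oscillation of a function on a set $I$ is denoted by $\osc_I$.

The constants $C,c>0$ depend only on $\mu$ and may change between occurrences; numbered constants stay fixed within a proof. Since $K\ge2$, multiplying $K$ by a constant only changes the $C$ in $e^{K^C}$. We may therefore assume that $K$ exceeds any given constant.

We write $X\preceq a$ if $\P(X>ua)\le Ce^{-u^c}$ for all $u\ge0$, uniformly in the parameters. Two elementary facts will be used repeatedly. First, if $X_i\preceq1$ uniformly in $i\in\Z$, then $\sup_iX_i/(1+|i|)^{1/4}\preceq1$. Second, $v^{CK^2}e^{-v^c}\le e^{K^{C'}}v^{-2}$ for $v\ge1$, so that $1\le X\preceq1$ implies $\E X^{CK^2}\le e^{K^{C'}}$.

\subsection{Estimates for the polymer}

The following estimates are from \cite{BSS,BS}.

\begin{proposition}\label{p:known}
Uniformly in $n\ge1$, the following hold.
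\begin{enumerate}[(a)]
\item $|h(0,0;0,n)|\preceq n^{1/3}$, and $\P(h(0,0;0,n)\ge un^{1/3})\ge e^{-Cu^{3/2}}$ for $u\ge1$.
\item For $j\ge0$, let $Z^{(j)}$ be the total weight of the paths from time $0$ to time $n$ that start in $[-n^{2/3},n^{2/3}]$ and visit a position of modulus at least $jn^{2/3}$. Then $\log Z^{(0)}\preceq n^{1/3}$ and $\P(\log Z^{(j)}\ge-cj^2n^{1/3})\le Ce^{-cj^3}$.
\item For $1\le m\le n^{2/3}$, $\osc_{[-m,m]}h(\cdot,0;0,n)\preceq\sqrt m$ and $\osc_{[-m,m]}h(0,0;\cdot,n)\preceq\sqrt m$.
\end{enumerate}
\end{proposition}

In the numbering of \cite{BS}, part (a) comes from Propositions 2.2--2.4, part (b) from Propositions 2.2, 2.6 and 2.7, and part (c) from Propositions 2.9--2.12. These are stated for large $n$; for bounded $n$ the claims hold because $\log Y_{\bf z}$ has exponential tails. The lower bound in (a) is stated there for $u\le cn^{2/3}$. For larger $u$ it follows by making the last weight large, since $\P(\log Y_{\bf z}\ge v)\ge ce^{-\mu v}$ for $v\ge0$.

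For a path $\xi$ from time $0$ to time $n$ starting at position $x$, let $\wt(\xi)$ be $e^{f(x)}$ times its weight. Let $\|\xi\|$ be the largest modulus of a position that it visits.

\begin{lemma}\label{l:strip}
Let $n\ge1$ and $l=n^{2/3}$. There is a random variable $1\le A\preceq1$, determined by the weights at times in $(0,n]$, such that for all $x,y\in\Z$,
\begin{align}
h(x,0;y,n)&\le A\sqrt l\,(1+|x|/l)^{1/4}-c(x-y)^2/n,\label{e:hup}\\
h(x,0;x,n)&\ge-A\sqrt l\,(1+|x|/l)^{1/4}.\label{e:hlow}
\end{align}
If $f$ satisfies \textbf{\textup{D$(K)$}} and $r\le n\le N$, then also
\begin{equation}\label{e:touch}
\sum_{\xi\text{ visits }[-jl,jl]}\wt(\xi)\,e^{\|\xi\|/\sqrt l}\le\exp\big(Cj(K+A)^2\sqrt l\,\big)\qquad\text{for all }j\ge1,
\end{equation}
and
\begin{equation}\label{e:var}
|F_n|\preceq K^2n^{1/3},\qquad \Var F_n\ge e^{-K^C}n^{2/3}.
\end{equation}
\end{lemma}

\subsection{Estimates for the free energy profile}

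Let $e^{G(y)}$ be the total weight of the paths from $(r+y,r-y)$ to $(N,N)$ whose first step is horizontal. The profile $G$ is independent of the weights at times up to $r$. The paths whose first step is vertical have total weight $e^{G(y-1)}$, so
\begin{equation}\label{e:split}
e^{F_N}=\sum_{x,y\in\Z}e^{f(x)+h(x,0;y,r)}\big(e^{G(y)}+e^{G(y-1)}\big).
\end{equation}

\begin{lemma}\label{l:G}
Let $r\le N/2$. Then $|G(0)|\preceq\sqrt L$ and $\max_y\{G(y)+cy^2/N\}\preceq\sqrt L$. If $N\ge C$, then $\osc_{[-m,m]}G\preceq\sqrt m$ for $1\le m\le L/2$.
\end{lemma}

Let $S$ be the random walk with $S_0=0$ whose step is the logarithm of the ratio of two independent gamma variables of shape $\mu/2$. The step has the symmetric, log-concave density $q(z)\propto(\cosh(z/2))^{-\mu}$. Let $q_n$ be the density of $S_n$. A \emph{bridge} always means a bridge of this walk.

\begin{lemma}\label{l:walk}
\begin{enumerate}[(a)]
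\item One can realize $S_x=B(T_x)$, where $T$ is a random walk independent of $B$ whose steps are positive, have mean $1$ and have a finite exponential moment.
\item $cn^{-1/2}e^{-Cz^2/n}\le q_n(z)\le Cn^{-1/2}$ for all $n\ge1$ and $z\in\R$.
\item Bridges are stochastically increasing in their endpoints. A bridge of length $n$ stays within $C\sqrt n$ of the interval between its two endpoint values with probability at least $1/2$.
\end{enumerate}
\end{lemma}

The next statement is a form of the Gibbs property of the inverse-gamma polymer, known from \cite{JO,BCD}. We include a derivation for the anti-diagonal.

\begin{proposition}\label{p:gibbs}
Let $r\le N/2$ and $N\ge C$. There are a $\sigma$-algebra $\mathcal W$ and a $\mathcal W$-measurable variable $\Theta\preceq\sqrt L$ with the following property. Take disjoint open subintervals of $[-L/2,L/2]$ with integer endpoints, and condition on $\mathcal W$ and on $G$ outside these intervals. Then the restrictions of $G$ to the intervals are independent. If $\mathbf Q$ is the conditional law of one of them, and $\mathbf B$ is the law of the bridge with the same endpoints, then
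\begin{enumerate}[(a)]
\item $\mathbf Q$ stochastically dominates $\mathbf B$;
\item $\mathbf Q(E)\ge\frac12\mathbf B(E\cap\{\text{the path is everywhere at least }\Theta\})$ for every event $E$.
\end{enumerate}
\end{proposition}

\subsection{Estimates for Brownian motion with a barrier}\label{s:bm}

A \emph{barrier} is a function $g:(0,\infty)\to[-\infty,\infty)$ that equals $-\infty$ outside a compact subset of $(0,\infty)$. A function defined on a smaller set, such as a restriction $g|_J$ or a function on integers, is extended by $-\infty$. Let $\cC_K$ be the set of barriers with $g(t)\le K\sqrt t$, and put
\[
\mathcal A_g=\{B(t)+g(t)\le0\text{ for all }t>0\},\qquad p(g)=\P(\mathcal A_g).
\]
The event $\mathcal A_g$ is a decreasing limit of events that involve finitely many times. The FKG inequality for the increments of $B$ therefore gives
\begin{equation}\label{e:fkg}
p(\max\{g,\tilde g\})\ge p(g)p(\tilde g).
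\end{equation}
For the same reason, Pr\'ekopa's theorem \cite{Pre} shows that $s\mapsto\log p(g+s\phi)$ is concave for every real-valued $\phi$. Let $I_k=[2^k,2^{k+1})$ for $k\in\Z$.

\begin{proposition}\label{p:lip}
Let $g,\tilde g\in\cC_K$, and let $\varepsilon_k=\inf\{\varepsilon\ge0:\tilde g(t)\le g(t)+\varepsilon\sqrt t\text{ on }I_k\}\in[0,\infty]$. Then
\[
p(\tilde g)\ge p(g)\exp\Big(-CK\sum_k\min\{\varepsilon_k,K\}\Big).
\]
In particular,
\begin{equation}\label{e:delete}
p(\tilde g)\ge(2t/s)^{-CK^2}p(g)\qquad\text{if }\tilde g\le g\text{ outside }[s,t].
\end{equation}
\end{proposition}

\begin{proposition}\label{p:reg}
For $g\in\cC_K$, $0\le s<t$ and $u\ge0$,
\[
\P\Big(\max_{v\in[s,t]}|B(v)-B(s)|\ge u\sqrt{t-s}\ \Big|\ \mathcal A_g\Big)\le e^{CK-u}.
\]
\end{proposition}

We shall also need to move a barrier horizontally. For $m>0$, define the barrier
\[
g^{[m]}(t)=(mt)^{1/4}+\sup\big\{g(s):s>0,\ |s-t|\le m^{1/4}t^{3/4}\big\},\qquad t\ge m .
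\]

\begin{proposition}\label{p:thick}
If $g\in\cC_K$, then $g^{[m]}\in\cC_{2K}$ and $p(g^{[m]})\ge e^{-CK^2}p(g)$.
\end{proposition}

\begin{proposition}\label{p:mult}
If $g\in\cC_K$ and $s>0$, then $1\le \dfrac{p(g)}{p(g|_{(0,s]})\,p(g|_{[s,\infty)})}\le e^{CK^2}$.
\end{proposition}

\section{Time correlations for a fixed profile: Proof of Theorem \ref{t:main}}\label{s:main}

By \eqref{e:var}, it is enough to bound the covariance. Write $\pi=\pi_+\pi_-$, where $\pi_\pm=p(f(\pm\,\cdot)|_{[\ell,L]})$. Both barriers belong to $\cC_K$, so \eqref{e:delete} gives
\begin{equation}\label{e:pilow}
\pi_\pm\ge(2L/\ell)^{-CK^2}.
\end{equation}
In this section $A$ is the variable of Lemma \ref{l:strip} with $n=r$.

\subsection{Upper bound in Theorem \ref{t:main}}

If $L/\ell$ is bounded by a constant, the upper bound follows from the Cauchy--Schwarz inequality, \eqref{e:var} and \eqref{e:pilow}. We therefore assume that $L/\ell$, and hence $N$, is large.

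Let $\mathcal B_j$ be the box of vertices with time in $(0,r]$ and position in $[-j\ell,j\ell]$. Let $\mathcal F_j$ be generated by its weights, with $\mathcal F_0$ trivial, and put $U_j=\E[F_r\mid\mathcal F_j]-\E[F_r\mid\mathcal F_{j-1}]$.

\begin{proposition}\label{p:U}
For $j\ge1$ we have $\|U_j\|_2\le e^{K^C}e^{-j^c}\sqrt\ell$.
\end{proposition}

The influence of a box on $F_N$ will be controlled by a function of $G$ alone. For $a\ge1$, set
\[
G^*=\max_y\big\{G(y)-|y|/\sqrt\ell\,\big\},\qquad
\Delta_a=a\sqrt\ell+G^*-\max_x\big\{G(x)+f(x)-a(\ell|x|)^{1/4}\big\}.
\]

\begin{proposition}\label{p:Delta}
For $a\ge1$ we have $\E\log(1+e^{\Delta_a})\le e^{K^C}a^{CK^2}\sqrt\ell\,\pi$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}, upper bound]
Fix $j$ and resample the weights in $\mathcal B_j$. Quantities in the new environment carry a prime. Paths that avoid $\mathcal B_j$ contribute equally to $e^{F_N}$ and $e^{F_N'}$. For the remaining paths, \eqref{e:split}, \eqref{e:touch} and the definition of $G^*$ give
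\[
e^{F_N}\le e^{F_N'}+\exp\big(Cj(K+A)^2\sqrt\ell+G^*\big).
\]
By \eqref{e:split} and \eqref{e:hlow},
\[
F_N'\ge\max_x\big\{G(x)+f(x)-A'(\ell|x|)^{1/4}\big\}-A'\sqrt\ell .
\]
The same bounds hold with the two environments exchanged. Hence
\[
|F_N-F_N'|\le\log(1+e^{\Delta_a})\qquad\text{with } a=Cj(K+A+A')^2 .
\]
The variable $U_j$ is centered and independent of $F_N'$, and $(U_j,a)$ is independent of $G$. We integrate over $G$ first and then use the Cauchy--Schwarz inequality:
\[
\E[U_jF_N]=\E[U_j(F_N-F_N')]\le e^{K^C}\sqrt\ell\,\pi\,\E\big[|U_j|\,a^{CK^2}\big]\le e^{K^C}j^{CK^2}e^{-j^c}\,\ell\,\pi .
\]
Since $F_r-\E F_r=\sum_jU_j$, summing over $j$ gives $\Cov(F_r,F_N)\le e^{K^C}\ell\,\pi$.
\end{proof}

\subsubsection{Proof of Proposition \ref{p:U}}

The bound for $U_1$ follows from \eqref{e:var}. For $j\ge1$, let $Z^{\rm in}$ be the sum of $\wt(\xi)$ over the paths to $(r,r)$ with $\|\xi\|\le j\ell$, and put $\tilde F=\log(Z^{\rm in}+e^{-j\sqrt\ell/2})$. This is $\mathcal F_j$-measurable, so $\|U_{j+1}\|_2\le\|F_r-\tilde F\|_2$.

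Every path to $(r,r)$ visits $[-\ell,\ell]$. Thus \eqref{e:touch} gives
\[
0\le e^{F_r}-Z^{\rm in}\le\exp\big((C(K+A)^2-j)\sqrt\ell\,\big).
\]
On the event $\{C(K+A)^2\le j/2,\ F_r\ge-j\sqrt\ell/4\}$ we obtain $|e^{\tilde F-F_r}-1|\le e^{-j/4}$. The complement of this event has probability at most $e^{K^C}e^{-j^c}$. On it we use $|F_r-\tilde F|\le2|F_r|+j\sqrt\ell+1$, the bound $\|F_r\|_4\le CK^2\sqrt\ell$ and the Cauchy--Schwarz inequality. \qed

\subsubsection{Proof of Proposition \ref{p:Delta}}

We first bound the relevant probability for a bridge.

\begin{lemma}\label{l:bridge}
Let $\ell\le m\le L/4$ and $b,\zeta\ge1$. If $\tilde S$ is a bridge on $[m,L/2]$ from $0$ to a point $z\ge-\zeta\sqrt L$, then
\[
\P\big(\tilde S_x+f(x)\le b(\ell x)^{1/4}\text{ for }m\le x\le L/2\big)\le e^{K^C}(b\zeta m/\ell)^{CK^2}\pi_+ .
\]
\end{lemma}

\begin{proof}
Fix $\theta_0\in(0,\mu/4]$ with $\E e^{2\sigma^2\theta_0^2T_1}<\infty$. Let $\theta=C_1\zeta/\sqrt L$ and $n=\lfloor\theta^{-2}\rfloor$, where $C_1\ge2$ is chosen below. If $\theta>\theta_0$ or $n<m$, then $L/\ell\le C\zeta^2m/\ell$, and the right side is at least $1$ by \eqref{e:pilow}. Assume neither holds.

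Let $\P^\theta$ be the law of the walk with step density proportional to $e^{-\theta z}q(z)$. This walk has the same bridges as $S$. Its steps have mean at most $-c\theta$ and variance at most $C$. For large $C_1$, Chebyshev's inequality gives $\P^\theta(S_{L/2}-S_m\le z)\ge1/2$. The event in the lemma is decreasing, so by Lemma \ref{l:walk}(c) its probability is at most twice the $\P^\theta$-probability of the same event for $S_x-S_m$. The event $\{S_m\le0\}$ is independent of these increments and has $\P^\theta$-probability at least $1/2$. Since $\E e^{-\theta S_n}\ge1$, the probability in the lemma is at most
\begin{equation}\label{e:tilt}
4\,\E\big[e^{-\theta S_n};\ S_x+f(x)\le b(\ell x)^{1/4}\text{ for }m\le x\le n\big].
\end{equation}

Write $S_x=B(T_x)$. Let $R$ be the least integer, at least $16$, such that $|T_x-x|\le x^{3/4}$ for all $x\ge R$. Exponential moments give $R\preceq1$. Put $m'=\max\{R,b^4m\}$, and define a barrier by $g_T(T_x)=f(x)$ for $m'\le x\le n$. For these $x$ we have $x/2\le T_x\le3x/2$. So $g_T\in\cC_{2K}$, and $g_T=-\infty$ outside $[m'/2,2\theta^{-2}]$.

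Condition on $T$ and apply the Cameron--Martin formula. The conditional expectation in \eqref{e:tilt} is at most
\[
e^{\sigma^2\theta^2T_n/2}\,p\big(t\mapsto g_T(t)-\sigma^2\theta t-(2m't)^{1/4}\big)\le e^{\sigma^2\theta^2T_n/2}\,e^{CK}p(g_T).
\]
Here we used Proposition \ref{p:lip}, in which the $\varepsilon_k$ are bounded by two geometric sequences with bounded sums. Next, $f|_{[m',n]}\le g_T^{[m']}$. Proposition \ref{p:thick}, followed by \eqref{e:delete} on $[\ell,m']$ and on $[n,L]$, gives
\[
p(g_T)\le e^{CK^2}p(f|_{[m',n]})\le(Cm'\zeta^2/\ell)^{CK^2}\pi_+ .
\]
This also holds when $m'>n$. Finally $m'\le Rb^4m$, $\E R^{CK^2}\le e^{K^C}$ and $\E e^{\sigma^2\theta^2T_n}\le C$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:Delta}]
Let $m_k=2^k\ell$, and let $k_*$ be the largest $k$ with $m_k\le L/4$. Put $D=\max G-\min_{[-L/2,L/2]}G$. Let $\cD_0$ be the whole space, and define
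\[
\cD_k=\big\{\osc_{[-m_k,m_k]}G>2^{k-1}\sqrt\ell\,\big\}\quad(1\le k\le k_*),\qquad \cD_*=\big\{D>2^{k_*-1}\sqrt\ell\,\big\}\supset\cD_{k_*}.
\]
By Lemma \ref{l:G}, $D\preceq\sqrt L$, $\P(\cD_k)\le C\exp(-2^{ck})$ and $\P(\cD_*)\le C\exp(-(L/\ell)^c)$.

Taking $x=0$ in the definition shows that $\Delta_a\le a\sqrt\ell+D$. The event $\cD_*$ therefore contributes at most $Ca\sqrt L\exp(-(L/\ell)^c)$ to the expectation. By \eqref{e:pilow} this is at most $e^{K^C}a\sqrt\ell\,\pi$.

Partition the complement of $\cD_*$ into events $\mathcal E_k$, $1\le k\le k_*$. On $\mathcal E_k$, the event $\cD_{k-1}$ occurs and none of $\cD_k,\dots,\cD_{k_*}$ does. There $G(y)-|y|/\sqrt\ell\le G(0)$ for all $|y|\ge m_k$, and so
\[
G^*\le\max_{[-m_k,m_k]}G\le\min_{[-m_k,m_k]}G+2^k\sqrt\ell .
\]
This has two consequences on $\mathcal E_k$. First, $\Delta_a\le(a+2^k)\sqrt\ell$. Second, if $\Delta_a\ge-v$ with $v\ge0$, then
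\begin{equation}\label{e:pers}
G(x)-G(\pm m_k)+f(x)\le b(\ell|x|)^{1/4}\quad\text{for }m_k\le\pm x\le L/2,\qquad b=v+2a+2^k .
\end{equation}
Condition on $\mathcal W$ and on $G$ outside $\{m_k<|x|<L/2\}$. This determines $\cD_{k-1}$ and
\[
\zeta=1+L^{-1/2}\max_\pm|G(\pm L/2)-G(\pm m_k)|\preceq1 .
\]
The two events in \eqref{e:pers} are then decreasing. Proposition \ref{p:gibbs}(a), with Lemma \ref{l:bridge} and its mirror image, gives
\[
\P(\mathcal E_k,\ \Delta_a\ge-v)\le e^{K^C}(2^kb)^{CK^2}\pi\,\E\big[\ind_{\cD_{k-1}}\zeta^{CK^2}\big]\le e^{K^C}(2^kb)^{CK^2}\exp(-2^{ck})\,\pi .
\]
Now use the inequality $\log(1+e^{\Delta})\le(1+\Delta_+)\sum_{v=0}^\infty e^{1-v}\ind\{\Delta\ge-v\}$, and sum over $v$ and $k$.
\end{proof}

\subsection{Lower bound in Theorem \ref{t:main}}

\begin{lemma}\label{l:hoeff}
We have $\displaystyle\Cov(F_r,F_N)\ge\int_\R\P(F_r>s)\,\E\big(s+G(0)-F_N\big)_+\,ds$.
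\end{lemma}

\begin{proof}
By Hoeffding's identity, $\Cov(F_r,F_N)=\int\Cov(\ind\{F_r>s\},F_N)\,ds$. Write
\[
F_N=\max\{F_N,s+G(0)\}-\big(s+G(0)-F_N\big)_+ .
\]
The first term is increasing in the weights, so its covariance with $\ind\{F_r>s\}$ is nonnegative by the FKG inequality. The positive part vanishes on $\{F_r>s\}$, because $F_N\ge F_r+G(0)$. Its covariance with the indicator is therefore exactly $-\P(F_r>s)\,\E(s+G(0)-F_N)_+$.
\end{proof}

It remains to show that $F_N-G(0)$ is of order $\sqrt\ell$ with probability of order $\pi$. We begin with the free walk.

\begin{lemma}\label{l:rwlow}
If $g\in\cC_K$ is a function on $\{1,\dots,n\}$, then
\[
\P\big(S_x+g(x)\le0\text{ and }|S_x|\le CK\sqrt n\ \text{ for }1\le x\le n\big)\ge e^{-CK^2}p(g).
\]
\end{lemma}

\begin{proof}
There is a constant $m_0\ge1$ such that, with probability at least $1/2$, we have $x/m_0\le T_x\le m_0x$ and $|T_x-x|\le m_0^{1/4}T_x^{3/4}$ for all $x\ge1$. Condition on such a $T$ and define $g_T(T_x)=g(x)$. Then $g_T\in\cC_{CK}$, and $g_T\le g^{[m_0]}$ outside $[1/m_0,m_0]$. By \eqref{e:delete} and Proposition \ref{p:thick}, $p(g_T)\ge e^{-CK^2}p(g)$. By Proposition \ref{p:reg} on $[0,m_0n]$, the bound on $|S_x|$ holds with probability at least $1/2$ given $\mathcal A_{g_T}$.
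\end{proof}

\begin{proposition}\label{p:Glow}
Let $N\ge C$, and let $g:\Z\setminus\{0\}\to[-\infty,\infty)$ satisfy $g(y)\le K\max\{\sqrt{|y|},|y|/\sqrt L\}$. Then
\[
\P\big(G(y)+g(y)\le G(0)\text{ for all }y\ne0\big)\ge e^{-CK^4}\,p(g|_{[1,L]})\,p(g(-\,\cdot)|_{[1,L]}).
\]
\end{proposition}

\begin{proof}
Let $M=L/8$. We resample twice.

\emph{Step 1: lifting $G$ above $\Theta$.} Choose a constant $C_1$, larger than the one in Lemma \ref{l:walk}(c), such that $\Theta\le C_1\sqrt L$ and $G(\pm4M)\ge-C_1\sqrt L$ with probability at least $1/2$. On this event apply Proposition \ref{p:gibbs}(a) to $(-4M,4M)$. By Lemma \ref{l:walk}(b) and (c), both values $G(\pm2M)$ exceed $3C_1\sqrt L$ with conditional probability at least $c$. By Lemma \ref{l:G} we can then choose a constant $C_2$ so that the event
\[
\Omega=\Big\{\Theta\le C_1\sqrt L,\quad G(\pm2M)\ge3C_1\sqrt L,\quad G(y)\le C_2\sqrt L-cy^2/N\ \text{ for }|y|\ge2M\Big\}
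\]
has probability at least $c$. On $\Omega$ we have $G(y)+g(y)\le CK^2\sqrt L$ for all $|y|\ge2M$.

\emph{Step 2: placing the maximum at the origin.} Condition on $\mathcal W$ and on $G$ outside $(-2M,2M)$, and assume that $\Omega$ occurs. Let $\tilde G$ be the bridge on $[-2M,2M]$ with the endpoints of $G$. Let $g_\pm(y)=g(\pm y)$ for $1\le y<M$, and $g_\pm(M)=2K\sqrt L$. Then $g_\pm\in\cC_{CK}$, and $p(g_\pm)\ge e^{-CK^2}p(g(\pm\,\cdot)|_{[1,L]})$ by \eqref{e:delete}. For a large constant $C_3$, require the following.
\begin{enumerate}[(i)]
\item $\tilde G(0)\in[C_3K^2\sqrt L,(C_3K^2+1)\sqrt L]$.
\item Each path $(\tilde G(\pm y)-\tilde G(0))_{1\le y\le M}$ lies in the event of Lemma \ref{l:rwlow} for $g_\pm$.
\item On each of $[M,2M]$ and $[-2M,-M]$, the path $\tilde G$ stays within $C_1\sqrt L$ of the interval between its two endpoint values.
\end{enumerate}
Consider the joint law of $\tilde G(0)$ and the two paths in (ii). With respect to the product of Lebesgue measure and two copies of the law of $S$, it has density
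\[
\frac{q_M\big(G(2M)-\tilde G(M)\big)\,q_M\big(G(-2M)-\tilde G(-M)\big)}{q_{4M}\big(G(2M)-G(-2M)\big)} .
\]
Under (i) and (ii) this is at least $L^{-1/2}e^{-CK^4}$, by Lemma \ref{l:walk}(b). Given $\tilde G$ on $[-M,M]$, condition (iii) has probability at least $1/4$. So (i)--(iii) hold with probability at least $e^{-CK^4}p(g_+)p(g_-)$.

Suppose they hold. For large $C_3$ we have $\tilde G\ge C_2\sqrt L\ge G(\pm2M)$ on $[-M,M]$. Hence $\tilde G\ge2C_1\sqrt L\ge\Theta$ everywhere. The desired inequality holds for $0<|y|\le M$ by (ii), and for $|y|\ge2M$ by (i) and Step 1. For $M\le|y|\le2M$, since we may assume $K\ge C_1$,
\[
\tilde G(y)+g(y)\le\tilde G(0)-2K\sqrt L+C_1\sqrt L+K\sqrt L\le\tilde G(0).
\]
Proposition \ref{p:gibbs}(b) transfers the bound from $\tilde G$ to $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}, lower bound]
We shall show that, for a constant $C_0$,
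\begin{equation}\label{e:goal}
\P\big(F_N\le G(0)+C_0K^3\sqrt\ell\,\big)\ge e^{-CK^4}\pi .
\end{equation}
To see that this suffices, restrict the integral in Lemma \ref{l:hoeff} to $s/\sqrt\ell\in[C_0K^3+1,C_0K^3+2]$. There the expectation is at least $e^{-CK^4}\sqrt\ell\,\pi$. Also $\P(F_r>s)\ge e^{-K^C}$, by $F_r\ge h(0,0;0,r)$ and Proposition \ref{p:known}(a). Thus $\Cov(F_r,F_N)\ge e^{-K^C}\ell\,\pi$.

If $L/\ell$ is bounded by a constant, \eqref{e:goal} follows from \eqref{e:var} and Lemma \ref{l:G}. So we may assume that $N$ is large. Work on the event $\{A\le C\}$, which has probability at least $1/2$ and is independent of $G$. Insert \eqref{e:hup} into \eqref{e:split}. Since
\[
\sum_{x,y}\exp\big(-\sqrt\ell(1+|x|/\ell)^{1/4}-c(x-y)^2/r\big)\le e^{C\sqrt\ell},
\]
we obtain $F_N\le\max_y\{G(y)+\hat f(y)\}$, where
\[
\hat f(y)=\max_x\big\{f(x)+C_1\sqrt\ell(1+|x|/\ell)^{1/4}-c_1(x-y)^2/r\big\}.
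\]
Write $\eta=|y|/\ell$ and $d=|x-y|/\ell$. The expression in braces is at most $\sqrt\ell\,(CK(1+\eta+d)-c_1d^2)$. Let $m=C_2K^2\ell$ with $C_2$ large. There are three cases.
\begin{itemize}
\item If $|y|\le m$, the expression is at most $CK^3\sqrt\ell$.
\item If $|y|>m$ and $d\ge\eta^{3/4}$, it is at most $-|y|/\sqrt\ell$.
\item If $|y|>m$ and $d<\eta^{3/4}$, it is at most $f(x)+(m|y|)^{1/4}$, and $|x-y|\le\ell^{1/4}|y|^{3/4}\le|y|/2$.
\end{itemize}
Put $g=\hat f-C_0K^3\sqrt\ell$, with $C_0$ so large that $g\le-\sqrt m$ on $[-m,m]$. Then $g$ satisfies the hypothesis of Proposition \ref{p:Glow} with $3K$ in place of $K$. Moreover,
\[
g|_{[1,L]}\le\max\big\{g_0,\ (f|_{[\ell,2L]})^{[m]}\big\},\qquad g_0(t)=-\max\{\sqrt m,t/\sqrt m\}\quad(1\le t\le L).
\]
Brownian scaling gives $p(g_0)\ge c$. By \eqref{e:fkg}, Proposition \ref{p:thick} and \eqref{e:delete}, we conclude that $p(g|_{[1,L]})\ge e^{-CK^2}\pi_+$. The negative half-line is treated in the same way. Proposition \ref{p:Glow} now gives \eqref{e:goal}.
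\end{proof}

\section{Autocorrelation exponents: Proofs of Theorems \ref{t:sqrt} and \ref{t:quenched}}\label{s:exp}

In this section constants may also depend on the profile in Theorem \ref{t:sqrt}, or on its law in Theorem \ref{t:quenched}. We first pass from $f$ to a continuous barrier.

\begin{lemma}\label{l:cont}
Let $f$ satisfy \textbf{\textup{D$(K)$}}, and let $\phi:[\ell,L]\to\R$ belong to $\cC_K$. Suppose that $|f(x)-\phi(t)|\le\varepsilon_k\sqrt t$ whenever $t\in I_k\cap[\ell,L]$ and $|x-t|\le1$. Then $|\log\pi_+-\log p(\phi)|\le CK^2+CK\sum_k\varepsilon_k$.
\end{lemma}

\begin{proof}
Proposition \ref{p:lip} bounds $\pi_+$ from below in terms of $p(\phi)$. For the other direction, every $t\in[\ell,L]$ is within distance $1$ of an integer in $[\ell,L]$. Hence $\phi(t)\le(f|_{[\ell,L]})^{[1]}(t)+\varepsilon_k\sqrt t$ on $I_k$. Apply Propositions \ref{p:lip} and \ref{p:thick}.
\end{proof}

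\subsection{Square-root profiles}

\begin{proof}[Proof of Theorem \ref{t:sqrt}]
\textbf{Assumption D$(K)$} holds with a single $K$ for all $r$ and $N$. If $a_+=-\infty$, then $\pi_+=1$. Otherwise apply Lemma \ref{l:cont} with $\phi(t)=\sigma a_+\sqrt t$. The sum of the $\varepsilon_k$ is bounded under \eqref{e:sum}, and it is $o(\log(L/\ell))$ if $\varrho(x)=o(\sqrt{|x|})$.

The estimate of $p(\phi)$ is classical \cite{Br}. The process $-e^{-s/2}B(e^s)/\sigma$ is a stationary Ornstein--Uhlenbeck process with generator $\frac12(\partial_u^2-u\partial_u)$, and $p(\phi)$ is the probability that it stays above $a_+$ for time $s=\log(L/\ell)$. This equals $\langle1,P_s1\rangle$ in Gaussian $L^2$, where $P_s$ is the killed semigroup. That semigroup is self-adjoint, with discrete spectrum and a positive ground state. Hence $p(\phi)\asymp(\ell/L)^{\nu(a_+)}$. The same argument applies to $\pi_-$, and Theorem \ref{t:main} completes the proof.
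\end{proof}

\subsection{Random walk profiles}

Define
\[
X(s,t)=-\log p\big(\beta V|_{[e^s,e^t]}\big),\qquad K_t=2+2\beta\sup_{1\le u\le e^t}|V(u)|/\sqrt u ,
\]
where $p$ integrates over $B$ only. By scaling, the law of $X(s,t)$ depends only on $t-s$. Gaussian tail bounds give $\|K_t^2\|_4\le C\log(2+t)$, and almost surely $K_t^2=O(\log t)$.

In \eqref{e:MM}, dropping the constraint on $[0,1]$ changes the probability by at most a random factor independent of $t$, by the FKG inequality. Replacing the level $\sigma$ by $0$ on $[1,e^t]$ costs a factor $e^{O(K_t)}$, by Proposition \ref{p:lip}. Therefore
\begin{equation}\label{e:lln}
X(0,t)/t\to\gamma(\beta)\qquad\text{almost surely.}
\end{equation}

\begin{proposition}\label{p:clt}
As $t\to\infty$, $(X(0,t)-\gamma(\beta)t)/\sqrt t$ converges in law to a nondegenerate centered Gaussian variable.
\end{proposition}

\begin{proof}
Define $\bar X(s,t)$ like $X(s,t)$, but with $V-V(e^s)$ in place of $V$. These variables are independent over non-overlapping intervals, and their law depends only on $t-s$. For $0\le s\le t$, Propositions \ref{p:lip} and \ref{p:mult} give $0\le\bar X(0,t)\le C(1+t)K_t^2$ and
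\begin{equation}\label{e:add}
|X(s,t)-\bar X(s,t)|\le CK_t^2,\qquad|\bar X(0,t)-\bar X(0,s)-\bar X(s,t)|\le CK_t^2 .
\end{equation}
Let $a(t)$ and $v(t)$ be the mean and variance of $\bar X(0,t)$, and let $\rho(t)=\|\bar X(0,t)-a(t)\|_4$. Splitting $[0,2t]$ in half gives
\begin{gather*}
|a(2t)-2a(t)|\le C\log(2+t),\qquad \sqrt{v(2t)}\le\sqrt{2v(t)}+C\log(2+t),\\
\rho(2t)\le\big(2\rho(t)^4+6v(t)^2\big)^{1/4}+C\log(2+t).
\end{gather*}
Iterating the last two inequalities shows that $v(t)\le Ct$ and $\rho(t)\le C\sqrt t$ for $t\ge1$. With \eqref{e:lln}, this implies $a(t)/t\to\gamma(\beta)$. Telescoping the first inequality then yields $a(t)=\gamma(\beta)t+O(\log t)$. From \eqref{e:add} we also get $|v(s+t)-v(s)-v(t)|\le C(s+t)^{2/3}$ for $s+t\ge1$. By the approximate subadditivity lemma \cite{dBE}, $v(t)/t$ converges to some $v_\infty\ge0$.

Split $[0,t]$ into $k=\lfloor t^{1/4}\rfloor$ equal parts. By \eqref{e:add}, $X(0,t)$ differs from a sum of $k$ independent copies of $\bar X(0,t/k)$ by $O(k\log t)=o(\sqrt t)$ in $L^1$. The centered fourth moments of these copies add up to $O(t^2/k)$. Lyapunov's theorem gives the Gaussian limit, with variance $v_\infty$.

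It remains to prove that $v_\infty>0$. Let $\phi(u)=\min\{u,\sqrt u,e^{t/2}\}$, so that $\int(\phi')^2\le1+t/4$. Set
\[
\psi_t(\varepsilon)=\E\big[-\log p\big(\beta(V+\varepsilon\phi)|_{[1,e^t]}\big)\big].
\]
This function is convex, by Pr\'ekopa's theorem. The Cameron--Martin formula gives $\psi_t'(0)=\sigma^{-2}\E[X(0,t)\int\phi'\,dV]$, so $\psi_t'(0)^2\le Ct\Var X(0,t)$ for $t\ge1$. By \eqref{e:fkg} and scaling, $\psi_t(-\varepsilon)\le\lceil t\rceil\psi_1(-\varepsilon)$. By dominated convergence we can fix $\varepsilon>0$ with $\psi_1(-\varepsilon)\le1/4$. Since $\psi_t(0)/t\to\gamma(\beta)\ge1/2$, convexity gives
\[
\psi_t'(0)\ge\frac{\psi_t(0)-\psi_t(-\varepsilon)}{\varepsilon}\ge ct
\]
for large $t$. Hence $\Var X(0,t)\ge ct$, and $v_\infty>0$ by \eqref{e:add}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:quenched}]
By strong approximation \cite{Maj}, we can couple $f$ and $V$ so that
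\[
|f(x)-\beta V(u)|\le\Xi|u|^{1/2-\delta}\qquad\text{whenever }|u|\ge1\text{ and }|x-u|\le1,
\]
where $\delta>0$ and $\Xi$ is a finite random variable. Then \textbf{D$(K)$} holds with
\[
K=2+\Xi+\beta\sup_u\frac{|V(u)|}{\max\{\sqrt\ell,\sqrt{|u|},|u|/\sqrt L\}} .
\]
By the law of the iterated logarithm, almost surely $K=O(\sqrt{\log\log N})$ uniformly in $r$. By scaling, $K/\sqrt{\log\log(N/r)}$ is tight as $N/r\to\infty$. Let $X'$ be defined like $X$ from the negative half of $V$; it is an independent copy of $X$. Theorem \ref{t:main} and Lemma \ref{l:cont} give
\[
\log\Corr(F_r,F_N)=-\tfrac13\log(N/r)-X(\log\ell,\log L)-X'(\log\ell,\log L)+O(K^C).
\]
Since $\log L-\log\ell=\frac23\log(N/r)$, part (ii) follows from Proposition \ref{p:clt}. For part (i), Proposition \ref{p:mult} and \eqref{e:lln} show that almost surely, uniformly in $0\le s\le t$,
\[
X(s,t)=X(0,t)-X(0,s)+O(K_t^2)=\gamma(\beta)(t-s)+o(t).
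\]
When $r\le N^{1-\varepsilon}$, $s=\log\ell$ and $t=\log L$, we have $t-s\ge\varepsilon t$, and the claim follows.
\end{proof}

\section{Proofs for the estimates in Section \ref{s:prelim}}\label{s:proofs}

\subsection{Proof of Lemma \ref{l:strip}}

Let $Z_{i,j}$ be the translate by $il$ of the variable $Z^{(j)}$ in Proposition \ref{p:known}(b). With the constant $c$ from there, put $A_i=\sup_{j\ge0}\{l^{-1/2}\log Z_{i,j}+cj^2\}$. If $A_i>u$, then either $\log Z_{i,0}>u\sqrt l/2$, or $\log Z_{i,j}>-cj^2\sqrt l$ for some $j$ with $cj^2>u/2$. So $A_i\preceq1$, and there is $1\le A\preceq1$ with
\begin{equation}\label{e:Zij}
\log Z_{i,j}\le\sqrt l\,\big(A(1+|i|)^{1/4}-cj^2\big)\qquad\text{for all integers }i\text{ and }j\ge0 .
\end{equation}
After enlarging $A$ by a constant factor, this gives \eqref{e:hup}.

For $|x|\le l/2$ we have $h(x,0;x,n)\ge h(x,0;0,n/2)+h(0,n/2;x,n)$. Parts (a) and (c) of Proposition \ref{p:known} give $-\min_{|x|\le l/2}h(x,0;x,n)\preceq\sqrt l$; for bounded $n$ this bound is immediate. Translating it by multiples of $l$, and enlarging $A$ again, gives \eqref{e:hlow}.

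For \eqref{e:touch}, note that \textbf{D$(K)$} implies $f(x)\le K(\sqrt l+|x|/\sqrt l)$. Assign to a path the pair $(i,d)$, where $il$ is the multiple of $l$ nearest to its start and its largest distance from $il$ lies in $[dl,(d+1)l)$. If the path visits $[-jl,jl]$, then $|i|\le j+d+1$ and $\|\xi\|\le(j+2d+2)l$. By \eqref{e:Zij}, the sum in \eqref{e:touch} is at most
\[
\sum_{d\ge0}C(j+d)\exp\Big(\sqrt l\,\big(C(K+A)(j+d)-cd^2\big)\Big)\le\exp\big(Cj(K+A)^2\sqrt l\,\big).
\]

Taking $j=1$ gives $h(0,0;0,n)\le F_n\le C(K+A)^2\sqrt l$, which proves the first part of \eqref{e:var}. In particular $F_n\le C_1K^2\sqrt l$ with probability at least $1/2$. By Proposition \ref{p:known}(a), $F_n\ge(C_1K^2+1)\sqrt l$ with probability at least $e^{-CK^3}$. The variance bound follows. \qed

\subsection{Proof of Lemma \ref{l:G}}

We have $G(y)\le h(y,r;0,N)$, so \eqref{e:hup} with $n=N-r$ gives the bound on the maximum. With $H(y)=h(y,r+1;0,N)$, we also have $e^{G(y)}=Y(Y'e^{H(y)}+Y''e^{H(y+1)})$, where $Y,Y',Y''$ are three weights next to $(r+y,r-y)$. The other two claims follow from parts (a) and (c) of Proposition \ref{p:known}, because the maximum of $|\log Y_{\bf z}|$ over $O(m)$ vertices is $\preceq\sqrt m$. The bound on $G(0)$ is immediate when $N$ is bounded. \qed

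\subsection{Proof of Lemma \ref{l:walk}}

Part (a) is the Gaussian mixture representation of \cite{BKS}. The product formula for the gamma function gives
\[
\E e^{\mathrm i\theta S_1}=\frac{|\Gamma(\mu/2+\mathrm i\theta)|^2}{\Gamma(\mu/2)^2}=\prod_{k\ge0}\Big(1+\frac{\theta^2}{(k+\mu/2)^2}\Big)^{-1}=\E e^{-\sigma^2\theta^2T_1/2}.
\]
Here $T_1=2\sigma^{-2}\sum_kE_k/(k+\mu/2)^2$, with independent standard exponential variables $E_k$. It has mean $1$ and a finite exponential moment.

Consequently $q_n(z)$ is a constant multiple of $\E[T_n^{-1/2}e^{-z^2/(2\sigma^2T_n)}]$. The lower bound in (b) follows from $\P(n/2\le T_n\le2n)\ge c$. The upper bound holds because $T_n$ is at least a constant times a gamma variable of shape $n$.

Since $q$ is log-concave, the density $\prod_xq(z_{x+1}-z_x)$ is log-supermodular in all its variables. Bridges therefore satisfy the FKG inequality and are stochastically increasing in their endpoints \cite{KR}. This reduces the rest of (c) to a bridge from $0$ to $0$. By (b), each half of such a bridge, read from its fixed end, has a bounded density with respect to the free walk. Kolmogorov's maximal inequality finishes the proof. \qed

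\subsection{Proof of Proposition \ref{p:gibbs}}

In this proof we use the unnormalized weights, which only shifts $G$ and $\Theta$ by a common constant. Let $n=N-r$. Rotate the lattice by $180^\circ$ so that $(N,N)$ becomes $(1,1)$, and put $\mathcal I=\{(i,j):i,j\ge1,\ i+j\le2n+1\}$. For $-n\le y<n$, $e^{G(y)}$ is then the partition function from $(1,1)$ to $(n-y,n+1+y)$, with both end weights included.

We use the geometric RSK correspondence on the Young diagram $\mathcal I$; see \cite{NZ} and \cite[Section 3]{BZ}. It is a bijection $(Y_{ij})\mapsto(t_{ij})$ of $(0,\infty)^{\mathcal I}$ that preserves Lebesgue measure in logarithmic coordinates, and it has two further properties.
\begin{itemize}
\item If $(i+1,j+1)\notin\mathcal I$, then $t_{ij}$ is the partition function from $(1,1)$ to $(i,j)$, and the product of the entries of $t$ on the diagonal through $(i,j)$ is $\prod_{i'\le i,\,j'\le j}Y_{i'j'}$.
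\item With $t=0$ outside $\mathcal I$,
\[
\Sigma:=\sum_{\mathcal I}\frac1{Y_{ij}}=\frac1{t_{11}}+\sum_{\mathcal I}\frac{t_{i-1,j}+t_{i,j-1}}{t_{ij}} .
\]
\end{itemize}
By inclusion--exclusion, $\prod_{\mathcal I}Y_{ij}$ is the product of the $t_{ij}$ with $i+j$ odd, divided by the product of those with $i+j$ even. So $(\log t_{ij})$ has density proportional to
\[
e^{-\Sigma}\prod_{i+j\text{ odd}}t_{ij}^{-\mu}\prod_{i+j\text{ even}}t_{ij}^{\mu}.
\]

Let $\mathcal W$ be generated by the $t_{ij}$ with $i+j\le2n-1$. Let $e^{u_y}=t_{ij}$ be the entry with $i+j=2n$ that is adjacent to $e^{G(y)}$ and $e^{G(y+1)}$, and let $\omega_y=t_{i-1,j}+t_{i,j-1}$. The variable $\omega_y$ is $\mathcal W$-measurable. Write $s_y=e^{-G(y)}+e^{-G(y+1)}$. Integrating out $u_y$ produces the factor
\[
\int_\R\exp\big(\mu u-s_ye^u-\omega_ye^{-u}\big)\,du=\Gamma(\mu)\,s_y^{-\mu}\,w(\omega_ys_y),\qquad w(s)=\E e^{-sY_{\bf 0}} .
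\]
Now $s_y^{-\mu}$ is proportional to $e^{\mu(G(y)+G(y+1))/2}q(G(y+1)-G(y))$. At every interior $y$, these exponentials cancel the factor $e^{-\mu G(y)}$ of the density. Hence the conditional law factorizes over the intervals, and on an interval $[a,b]$,
\[
\frac{d\mathbf Q}{d\mathbf B}\ \propto\ \Phi:=\prod_{y=a}^{b-1}w(\omega_ys_y).
\]
The function $\Phi$ is increasing in the path, so (a) follows from the FKG inequality for bridges.

Next, $0\le1-w(s)\le Cs^{\min\{1,\mu/2\}}$. Put $\Theta=\max_y\log\omega_y+C_1\log N$. For large $C_1$ we have $\Phi\ge1/2$ on paths that are everywhere at least $\Theta$. Since $\Phi\le1$ always, (b) follows. Finally, the formula for $\Sigma$ gives $\omega_y\le\Sigma e^{u_y}\le\Sigma^2e^{G(y)}$, and $\E\Sigma\le CN^2$. With Lemma \ref{l:G}, this shows that $\Theta\preceq\sqrt L$ after normalization. \qed

\subsection{Proof of Proposition \ref{p:lip}}

Replacing $g$ by $\min\{g,\tilde g\}$ does not decrease $p(g)$ and does not change the $\varepsilon_k$. So assume $g\le\tilde g$. We change $g$ into $\tilde g$ on one interval $I_k$ at a time. Only finitely many intervals matter, and all intermediate barriers lie in $\cC_K$. It is thus enough to treat barriers that differ on a single $I_k$.

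By scaling, $\P(B(t)\le-2K\sqrt t\text{ on }I_k)\ge e^{-CK^2}$. By \eqref{e:fkg}, raising $g$ on $I_k$ to any values at most $2K\sqrt t$ therefore reduces $p$ by at most a factor $e^{CK^2}$. This settles the case $\varepsilon_k\ge K$.

It also shows that $\psi(s)=\log p(g+s\sqrt t\,\ind_{I_k})$ satisfies $\psi(K)\ge\psi(0)-CK^2$. The function $\psi$ is concave, so $\psi(s)\ge\psi(0)-CKs$ for $0\le s\le K$. If $\varepsilon_k<K$, take $s=\varepsilon_k$. For \eqref{e:delete}, note that $[s,t]$ meets at most $2\log_2(2t/s)$ of the intervals $I_k$. \qed

\subsection{Proof of Proposition \ref{p:reg}}

Fix a sign. Let $\mathcal H$ be the event that $\pm(B-B(s))$ reaches $u\sqrt{t-s}$ during $[s,t]$. Let $\tau$ be the first time it does so, with $\tau=t$ off $\mathcal H$. With $\theta=(t-s)^{-1/2}$, define
\[
\frac{d\tilde\P}{d\P}=\exp\Big(\pm\theta\big(B(\tau)-B(s)\big)-\tfrac12\sigma^2\theta^2(\tau-s)\Big).
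\]
On $\mathcal H$ this density is at least $e^{u-\sigma^2/2}$. By Girsanov's theorem there is a $\tilde\P$-Brownian motion $\tilde B$ with $|B(v)-\tilde B(v)|\le\phi(v):=\sigma^2\theta\min\{v,t-s\}$ for all $v\ge0$. Since $\sum_k\sup_{v\in I_k}\phi(v)/\sqrt v\le C$, Proposition \ref{p:lip} gives
\[
\P(\mathcal H\cap\mathcal A_g)\le Ce^{-u}\,\tilde\P(\mathcal A_g)\le Ce^{-u}\,p(g-\phi)\le e^{CK-u}p(g).
\]
Add the bounds for the two signs. \qed

\subsection{Proof of Proposition \ref{p:thick}}

The inclusion $g^{[m]}\in\cC_{2K}$ holds because $s\le2t$ in the definition. By scaling we may take $m=1$. Let $g_1(s)=g(s)+Ks^{2/5}\ind\{s\ge1\}$. This barrier lies in $\cC_{2K}$, and $p(g_1)\ge e^{-CK^2}p(g)$ by Proposition \ref{p:lip}.

Apply Proposition \ref{p:reg} to the intervals $J_i=[i-3i^{3/4},i+3i^{3/4}]$, $i\ge81$, with $u=CK+2\log i$. Given $\mathcal A_{g_1}$, with probability at least $1/2$ we have $\osc_{J_i}B\le CKi^{3/8}\log i$ for all these $i$. On this event, if $t$ exceeds a constant $t_0$ and $|s-t|\le t^{3/4}$, then
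\[
B(t)+g(s)+t^{1/4}\le-Ks^{2/5}+CKt^{3/8}\log t+t^{1/4}\le0 .
\]
Thus $p(g^{[1]}|_{[t_0,\infty)})\ge p(g_1)/2$. Use \eqref{e:delete} to restore the barrier on $[1,t_0]$. \qed

\subsection{Proof of Proposition \ref{p:mult}}

The lower bound is \eqref{e:fkg}. For the upper bound, Proposition \ref{p:reg} and the independence of increments give
\begin{align*}
p(g)&\le2\,\P\big(\mathcal A_g,\ B(s)\ge-CK\sqrt s\big)\\
&\le2\,p(g|_{(0,s]})\,\P\big(B(t)-B(s)+g(t)\le CK\sqrt s\text{ for all }t\ge s\big)\\
&\le4\,p(g|_{(0,s]})\,p\big(g|_{[s,\infty)}-CK\sqrt s\big).
\end{align*}
In the last step we intersected with the independent event $\{B(s)\le0\}$. By Proposition \ref{p:lip}, removing the shift $CK\sqrt s$ costs a factor at most $e^{CK^2}$. \qed

\section{Parallel results for the KPZ fixed point}\label{s:fp}

Let $\mathcal L$ be the directed landscape \cite{DOV}. For $\mathfrak f:\R\to[-\infty,\infty)$ with $\mathfrak f(0)=0$, the height of the KPZ fixed point \cite{MQR} above the origin is
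\[
\mathfrak h_t=\sup_u\{\mathfrak f(u)+\mathcal L(u,0;0,t)\}.
\]
Let $\mathfrak B$ be a two-sided Brownian motion with $\Var\mathfrak B(1)=2$.

\begin{theorem}\label{t:fp}
There is an absolute constant $C$ such that, if $K\ge2$, $0<\tau\le1/2$ and $\mathfrak f(u)\le K\max\{\tau^{1/3},|u|^{1/2},|u|\}$ for all $u$, then
\[
e^{-K^C}\le\frac{\Cov(\mathfrak h_\tau,\mathfrak h_1)}{\tau^{2/3}\,\P\big(\mathfrak B(u)+\mathfrak f(u)\le0\text{ for }\tau^{2/3}\le|u|\le1\big)}\le e^{K^C}.
\]
For almost every $\mathfrak f$ sampled from the law of $\beta\mathfrak B$, $\beta>0$, we have $\Cov(\mathfrak h_\tau,\mathfrak h_1)=\tau^{\frac23+\frac43\gamma(\beta)+o(1)}$ as $\tau\to0$.
\end{theorem}

\begin{proof}
Zhang \cite{Zh} proved that the rescaled free energy of the inverse-gamma polymer converges in law to $\mathcal L$, uniformly on compact sets. In our coordinates this gives
\[
\frac{h(\lfloor\chi uN^{2/3}\rfloor,0;0,\lfloor tN\rfloor)}{\kappa N^{1/3}}\ \Longrightarrow\ \mathcal L(u,0;0,t)
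\]
jointly for finitely many $(u,t)$. The constants, fixed by the one-point limit and the curvature of the limit shape, are $\kappa=(-\Psi_2(\mu/2))^{1/3}$ and $\chi=2\kappa^2/\sigma^2$. We take $\mu=1$.

Suppose first that $\mathfrak f$ is finite at only finitely many points. Put $f(\lfloor\chi uN^{2/3}\rfloor)=\kappa N^{1/3}\mathfrak f(u)$ at these points and $f=-\infty$ elsewhere, and let $r=\lfloor\tau N\rfloor$. For large $N$, \textbf{Assumption D$(CK)$} holds. The pair $(F_r,F_N)/(\kappa N^{1/3})$ converges in law to $(\mathfrak h_\tau,\mathfrak h_1)$. Its fourth moments are at most $CK^8$ by \eqref{e:var}, so the covariances converge.

The process $B(\chi uN^{2/3})/(\kappa N^{1/3})$ has the law of $\mathfrak B$. By \eqref{e:delete}, the probability $\pi$ changes by a factor $e^{O(K^2)}$ if its constraints are replaced by those at the points with $\tau^{2/3}\le|u|\le1$. The resulting probability converges to the one in the statement. Theorem \ref{t:main} now gives the bounds.

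For general $\mathfrak f$, restrict it to increasing finite sets containing $0$. Choose these so that the resulting points are dense both in the graph of $\mathfrak f$ and in its part above $\{\tau^{2/3}\le|u|\le1\}$. The Brownian probabilities decrease to the desired one. The heights increase to $\mathfrak h_\tau$ and $\mathfrak h_1$ with bounded fourth moments, so the bounds pass to the limit.

If $\mathfrak f$ has the law of $\beta\mathfrak B$, then almost surely we may take $K=O(\sqrt{\log\log(1/\tau)})$. Time inversion, applied to both Brownian motions, turns the constraint on $[\tau^{2/3},1]$ into the same constraint on $[1,\tau^{-2/3}]$. By \eqref{e:lln}, each half-line contributes a factor $\tau^{2\gamma(\beta)/3+o(1)}$.
\end{proof}

\end{document}
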